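\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mon}{mon}
\DeclareMathOperator{\wt}{wt}

\title{Depth-3 Polynomial Calculus over $\F_3$ needs exponential size to refute random 3-CNFs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a random 3-CNF with $n$ variables and $O(n)$ clauses requires, with high probability, refutations of size $2^{\Omega(n)}$ in Depth-3 Polynomial Calculus over $\F_3$. This is Polynomial Calculus with arbitrarily many extension variables for affine forms, and it contains Polynomial Calculus over both the Boolean and the Fourier basis. We place no restriction on the monomials, and we allow every sound inference from two premises. To our knowledge, no superpolynomial CNF lower bound was known for this system over any field of odd characteristic. Over every odd prime field, we obtain the same bound for random $k$-CNFs against proofs that use both bases together with any number of $\{0,1\}$-valued extension variables of degree less than $k$.
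\end{abstract}

\section{Introduction}

Polynomial Calculus (PC) \cite{cei} is well understood when its variables take values in $\{0,1\}$: degree lower bounds are known for many formulas \cite{bgip,ar,mn}, and they imply size lower bounds \cite{ips}. Size is sensitive to the choice of variables, however. Over the Fourier basis $\{+1,-1\}$, Tseitin formulas have short refutations in spite of their linear degree. Sokolov \cite{sok} proved the first size lower bounds over this basis, including one for random 11-CNFs, and Mouli \cite{mouli} showed that neither basis simulates the other.

One would therefore like lower bounds that survive every affine change of variables. \emph{Depth-3 PC} \cite{gh,imp20} lets the prover name any number of affine forms and use the names as variables, so that the lines are $\Sigma\Pi\Sigma$ circuits. It is the first level of the hierarchy of constant-depth algebraic systems studied by Impagliazzo, Mouli and Pitassi \cite{imp20}. The lower bounds for PC with extension variables in \cite{imp23,dmm} need the number of such variables to be subquadratic, and each of them to have limited arity.

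Recently Braun \cite{braun} proved an exponential lower bound for resolution over parities. Pang \cite{pang} extended the method and showed that linear PC degree implies exponential size in resolution over polynomial equations of constant degree modulo $p$. Conneryd \cite{conneryd} proved that random $(\log n)$-CNFs are hard for depth-2 Frege with modular gates. Over $\F_2$, a product of affine forms is the indicator of an affine subspace, which is the kind of object these methods handle. Over $\F_3$ this is no longer so. The form $1+x_i$ is the Fourier variable, a single monomial can compute parity, and the Tseitin formulas show that no degree--size relation holds. A lower bound has to deal with counting modulo $2$ and modulo $3$ in the same line.

We prove such a bound. It holds for \emph{semantic} refutations, in which a line may be any equation that follows on the Boolean cube from two earlier ones. Size is the number of product gates, however many factors they have.

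\begin{theorem}\label{thm:f3}
Fix $k\ge 3$ and $\rho>0$. With high probability, a random $k$-CNF with $n$ variables and $\lceil\rho n\rceil$ clauses has no Depth-3 PC refutation over $\F_3$ of size less than $2^{\Omega(n)}$. The same holds for semantic refutations whose lines are $\Sigma\Pi\Sigma$ circuits over $\F_3$.
\end{theorem}

For $\rho>2^k\ln 2$ these formulas are unsatisfiable with high probability, and the exponent is optimal up to a constant factor. The theorem covers resolution over linear equations modulo $3$. It also covers static certificates $\sum_C q_CA_C=1$, where the $A_C$ are the clause polynomials and the $q_C$ are arbitrary $\Sigma\Pi\Sigma$ circuits, since the partial sums form a semantic refutation. For comparison, the CNF lower bounds of \cite{hlt} for such certificates concern read-once branching programs.

The method applies over every odd prime field, provided that the extension variables other than the Fourier variables are $\{0,1\}$-valued. The bound on their number in \cite{imp23,dmm} is then not needed.

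\begin{theorem}\label{thm:fp}
Fix an odd prime $p$, integers $k\ge3$ and $1\le d<k$, and $\rho>0$. Consider PC over $\F_p$ with Boolean variables, Fourier variables, and any number of extension variables for $\{0,1\}$-valued polynomials of degree at most $d$. With high probability, a random $k$-CNF with $n$ variables and $\lceil\rho n\rceil$ clauses requires size $2^{\Omega(n)}$ in this system, even for semantic refutations.
\end{theorem}

Both theorems also have explicit versions, for formulas that are easy for PC over $\F_2$ (Lemma \ref{lem:explicit}). In their semantic form both are sharp. If $d\ge k$, the statement that the first $i$ clauses hold can be written with two terms, so every unsatisfiable $k$-CNF has a short semantic refutation. The same happens for 3-CNFs and $\Sigma\Pi\Sigma$ lines over $\F_p$ when $p\ge5$, since a clause then says that the sum of its literals is nonzero. We do not obtain lower bounds for syntactic Depth-3 PC over larger fields. One obstacle is that products of affine forms can then encode quadratic phases: over $\F_5$ we have $1+x+y=2^{x+y+xy}$ for $x,y\in\{0,1\}$.

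The proof has two steps. We first find a polynomial $g$ of low degree on whose support every product gate equals one Fourier monomial times a polynomial of low degree. We then separate the Fourier monomials by splitting on a set of variables that the formula can do without. The use of a common multiplier $g$ is due to Braun \cite{braun}. Combining it with Razborov--Smolensky approximations \cite{raz87,smo87} whose errors are measured by rank is due to Pang \cite{pang}. The splitting is a form of Sokolov's Split operation \cite{sok}.

Two ingredients join these ideas. The first is a structure lemma for products of affine forms on the Boolean cube. It replaces the fact, used in \cite{gk,gr}, that a product of high rank vanishes on most of $\F_3^n$; that fact is false on the cube. The second is a way to choose $g$ so that it vanishes exactly on the errors and has a top monomial on which we can split. For a random monomial of density $\varepsilon$, the first requirement fails with probability $e^{-\Omega(\varepsilon^d n)}$, and the second holds with probability $e^{-O(\varepsilon^k n)}$. When $d<k$ and $\varepsilon$ is small, both can be met.

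\section{Preliminaries}

Throughout, $p$ is an odd prime. We identify polynomials over $\F_p$ with the functions they compute on the cube $\{0,1\}^n$. The Fourier variables are $X_i=1-2x_i$. For $v\subseteq[n]$ we put $X^v=\prod_{i\in v}X_i$, so that $X^uX^v=X^{u\oplus v}$, where $\oplus$ is symmetric difference. Every function $f$ has a unique expansion in these monomials, and $\mon(f)$ is the set of $v$ that occur in it. Degree is the same in the variables $x_i$ and $X_i$, and so is the notion of an affine form.

We write $\supp(f)$ for the set of points where $f\ne0$, and $\one_Y$ for the indicator of a set $Y$. The \emph{density} of $Y$ is $|Y|/2^n$. For a clause $C$, let $A_C$ be the indicator of the points that falsify $C$. Finally, $\mu_\varepsilon$ is the distribution on subsets of $[n]$ that includes each element independently with probability $\varepsilon$.

\begin{definition}[Low-degree consequences]
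For a CNF $F$, let $J_\Delta(F)$ be the smallest linear space that contains $A_C$ for every clause $C$ of $F$ of width at most $\Delta$, and contains $X_if$ whenever it contains a function $f$ of degree at most $\Delta-1$.
\end{definition}

If $1\in J_\Delta(F)$ and $\Delta\ge2$, then $F$ has a PC refutation of degree at most $\Delta$. We will use the following property repeatedly:
\begin{equation}\label{eq:closed}
f\in J_\Delta(F),\quad \deg f+|v|\le\Delta\quad\Longrightarrow\quad X^vf\in J_\Delta(F).
\end{equation}
The property $1\in J_\Delta(F)$ is preserved when variables of $F$ are set to constants or identified with each other.

\begin{definition}[Terms]
A \emph{product term} is a product of any number of affine forms. A \emph{term of type $d$} is a function $c\,X^v\one_Y$, where $c\in\F_p$ and $Y$ is the set of common zeros of any number of polynomials of degree at most $d$.
\end{definition}

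\begin{definition}[Semantic refutation]
A \emph{semantic refutation} of $F$ is a sequence of functions $f_1,\dots,f_L=1$, each given as a sum of terms. Every $f_i$ has two premises and vanishes wherever both premises vanish. A premise is an earlier line, a polynomial $A_C$ with $C\in F$, or the zero function. The \emph{size} of the refutation is its total number of terms.
\end{definition}

A \emph{Depth-3 PC refutation} is a PC refutation of the clause polynomials, the Boolean axioms, and any set of axioms $y_j-\ell_j(x)$, where the $y_j$ are new variables and the $\ell_j$ are affine forms. Its size is its number of monomials. Substituting $\ell_j$ for $y_j$ gives a semantic refutation with product terms and no larger size. In the same way, the monomials of the system in Theorem \ref{thm:fp} become terms of type $d$.

We need three known facts. The first is standard.

\begin{lemma}\label{lem:support}
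The support of a nonzero function of degree at most $w$ has density at least $2^{-w}$.
\end{lemma}

\begin{lemma}[Harris \cite{harris}]\label{lem:harris}
If $\mathcal E_1,\dots,\mathcal E_t$ are families of subsets of $[n]$, each closed under taking subsets, then $\mu_\varepsilon(\bigcap_i\mathcal E_i)\ge\prod_i\mu_\varepsilon(\mathcal E_i)$.
\end{lemma}

For a set $\Gamma$ of clauses, let $N(\Gamma)$ be the set of variables that occur in $\Gamma$, and let $\partial\Gamma$ be the set of those that occur in exactly one of its clauses.

\begin{lemma}[Alekhnovich--Razborov \cite{ar}; see also \cite{mn}]\label{lem:ar}
Let $c>0$, and let $F$ be a CNF of width at most $cs/2$ in which $|\partial\Gamma|\ge c|\Gamma|$ for every set $\Gamma$ of at most $s$ clauses. Then, over any field, every PC refutation of $F$ has degree at least $cs/2$.
\end{lemma}

\section{Proof of the main theorem}

\subsection{The formulas}

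We need formulas that stay hard when some variables are not allowed to help satisfy them. For $Q\subseteq[n]$, let $C^Q$ be the clause $C$ with all literals on variables in $Q$ deleted, and let $F^Q=\{C^Q: C\in F\}$.

\begin{definition}[Robust formula]
A CNF $F$ on $n$ variables is \emph{$(a,D,\alpha)$-robust} if there is a family $\cB$ of subsets of $[n]$, called \emph{obstructions}, such that:
\begin{enumerate}
\item every obstruction has at least $a$ elements, and for each $j$ at most $D^jn$ obstructions have $j$ elements;
\item if $|Q|\le\alpha n$ and $Q$ contains no obstruction, then $1\notin J_{\alpha n}(F^Q)$.
\end{enumerate}
\end{definition}

A random $k$-CNF consists of independent clauses, each chosen uniformly among the clauses with $k$ distinct variables. Call a set of clauses \emph{connected} if it is connected in the graph that joins two clauses when they share a variable. The next lemma is proved in the Appendix.

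\begin{lemma}\label{lem:random}
For $k\ge3$ and $\rho>0$ there are $\beta>0$ and $D_0\ge1$ such that, with high probability, a random $k$-CNF with $\lceil\rho n\rceil$ clauses has the following properties.
\begin{enumerate}
\item Every set $\Gamma$ of at most $\beta n$ clauses has $|N(\Gamma)|\ge(k-1.1)|\Gamma|$.
\item For every $s\ge 1$, there are at most $D_0^sn$ connected sets of $s$ clauses.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:robust}
For large $n$, a $k$-CNF with the two properties in Lemma \ref{lem:random} is $(k,D,\beta/20)$-robust, where $D$ depends only on $k$ and $D_0$.
\end{lemma}

\begin{proof}
For each nonempty connected $\Gamma$ with $|\Gamma|\le\beta n$, declare every subset of $N(\Gamma)$ of size $|N(\Gamma)|-|\Gamma|+1$ to be an obstruction. This size equals $k$ if $|\Gamma|=1$. Otherwise it is at least $(k-2.1)|\Gamma|+1\ge 2k-3.2>k-1$. So every obstruction has at least $k$ elements. An obstruction of size $j$ comes from a set $\Gamma$ with $|\Gamma|\le 2j$, so there are at most $2j(2^kD_0)^{2j}n\le D^jn$ of them, for a suitable $D$.

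Now suppose that $|Q|\le\beta n/20$ and that $Q$ contains no obstruction. Then
\begin{equation}\label{eq:hall}
|N(\Gamma)\setminus Q|\ge|\Gamma|\qquad\text{whenever }|\Gamma|\le\beta n .
\end{equation}
For connected $\Gamma$ this is the definition of the obstructions, and the general case follows by summing over components. For the same sets $\Gamma$ we also have $|\partial\Gamma|\ge2|N(\Gamma)|-k|\Gamma|\ge0.8|\Gamma|$.

We use the usual closure argument. Let $\Gamma_0$ be a largest set with $|\Gamma_0|\le\beta n$ and $|\partial\Gamma_0\setminus Q|\le0.4|\Gamma_0|$; the empty set qualifies. Then $0.4|\Gamma_0|\le|Q|$, so $|\Gamma_0|\le\beta n/2$. Let $\Gamma$ be nonempty and disjoint from $\Gamma_0$, with $|\Gamma|\le\beta n/2$. We have $\partial(\Gamma\cup\Gamma_0)\subseteq\partial\Gamma_0\cup(\partial\Gamma\setminus N(\Gamma_0))$, so the maximality of $\Gamma_0$ gives
\[
|\partial\Gamma\setminus(Q\cup N(\Gamma_0))|>0.4|\Gamma| .
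\]

By \eqref{eq:hall} and Hall's theorem, the clauses of $\Gamma_0$ have distinct representative variables outside $Q$. Set each representative so as to satisfy its clause, and set the other variables of $N(\Gamma_0)\setminus Q$ arbitrarily. What remains of $F^Q$ satisfies the hypothesis of Lemma \ref{lem:ar} with $c=0.4$ and $s=\lfloor\beta n/2\rfloor$. Hence $1\notin J_{\beta n/20}(F^Q)$.
\end{proof}

Explicit robust formulas come from composition with majority. Given a CNF $G$, replace each variable $z_i$ by the majority of a block of $2a-1$ new variables. Each clause of $G$ yields one clause for every way of choosing $a$ variables from each of its blocks, and the chosen variables inherit the sign of $z_i$.

\begin{lemma}\label{lem:explicit}
Fix $a\ge 2$, and let $G$ range over the unsatisfiable Tseitin formulas on a family of 3-regular expanders. For some $\alpha>0$, the composed formulas are $(a,4,\alpha)$-robust for large $n$. They have PC refutations of constant degree over $\F_2$.
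\end{lemma}

\begin{proof}
Let the obstructions be the $a$-element subsets of the blocks. If $Q$ contains none of them, then every clause keeps a literal from each of its blocks after $Q$ is deleted. Identifying the remaining variables of block $i$ with $z_i$ turns the resulting formula into $G$, which needs linear degree in odd characteristic \cite{bgip}. Over $\F_2$, each composed vertex equation involves a constant number of variables and so is derivable in constant degree. These equations sum to $1=0$.
\end{proof}

\subsection{The lower bound}

From now on we fix $p$ and $d\ge1$. A \emph{term} means a term of type $d$ or, if $p=3$ and $d\ge2$, also a product term. The following theorem simplifies all the terms of a refutation at once. Its proof is in Section \ref{sec:mult}.

\begin{theorem}[Multiplier theorem]\label{thm:mult}
Let $\tau_1,\dots,\tau_S$ be terms, let $r\ge1$ be an integer, and let $0<\varepsilon<1/2$. Except with probability at most $S\exp(-r\varepsilon^d/2)$ over $T\sim\mu_\varepsilon$, there is a function $g$ such that:
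\begin{enumerate}
\item $\deg g=|T|$ and $T\in\mon(g)$;
\item each $\tau_i$ agrees on $\supp(g)$ with a function $X^{v_i}P_i$, where $\deg P_i\le49(|T|+pdr)$.
\end{enumerate}
\end{theorem}

The sets $v_i$ may be large, so this does not yet give a proof of low degree. The next lemma deals with them. It amounts to applying the Split operation of \cite{sok} to all the variables of a set $Q$ at once.

\begin{lemma}\label{lem:split}
Suppose that $1\notin J_\Delta(F^Q)$. Let $\cM$ be a family of subsets of $[n]$ such that $|m\oplus m'|\le\Delta/3$ whenever $m,m'\in\cM$ and $m\cap Q=m'\cap Q$. Then there is a linear space $\cN$ of functions with the following properties.
\begin{enumerate}
\item[(a)] If $C\in F$ and $\mon(A_C)\subseteq\cM$, then $A_C\in\cN$.
\item[(b)] If $f\in\cN$ and $\mon(X^uf)\subseteq\cM$, then $X^uf\in\cN$.
\item[(c)] If $f\in\cN$ and $b\subseteq Q$, then the number of $v\in\mon(f)$ with $v\cap Q=b$ is not one.
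\end{enumerate}
\end{lemma}

\begin{proof}
Write $J=J_\Delta(F^Q)$. For $b\subseteq Q$, let $f_b$ be the part of the expansion of $f$ that consists of the monomials $X^v$ with $v\cap Q=b$. For every $b$ of the form $m\cap Q$ with $m\in\cM$, fix one such $m$ and call it $m_b$. If $\mon(f)\subseteq\cM$, then $X^{m_b}f_b$ has degree at most $\Delta/3$ and involves no variable of $Q$. Define
\[
\cN=\{f:\ \mon(f)\subseteq\cM,\ \text{and }X^{m_b}f_b\in J\text{ for all such }b\}.
\]

For (a), note that $A_C$ is $A_{C^Q}$ times a function of the variables in $Q$. So a nonzero part $(A_C)_b$ is a scalar multiple of $X^bA_{C^Q}$. The polynomial $A_{C^Q}$ is a product of factors $(1\pm X_i)/2$, so its constant term is nonzero and $b\in\cM$. Hence $|m_b\oplus b|\le\Delta/3$ and $\deg A_{C^Q}\le\Delta/3$. By \eqref{eq:closed}, $X^{m_b}(A_C)_b\in J$.

For (b), suppose that $f_b\ne0$, and let $b'=b\oplus(u\cap Q)$. Then $(X^uf)_{b'}=X^uf_b$, and
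\[
X^{m_{b'}}X^uf_b=X^{u'}\cdot X^{m_b}f_b,\qquad\text{where } u'=m_{b'}\oplus u\oplus m_b .
\]
For any $v\in\mon(f_b)$, the set $u'$ is the symmetric difference of $m_{b'}\oplus(u\oplus v)$ and $v\oplus m_b$. Each of these is disjoint from $Q$ and has size at most $\Delta/3$. So \eqref{eq:closed} applies again.

If (c) failed, $J$ would contain a monomial $X^v$ with $|v|\le\Delta/3$. It would then contain $X^vX^v=1$.
\end{proof}

We can now prove the size lower bound in its general form. Together with Lemmas \ref{lem:random} and \ref{lem:robust}, it gives Theorem \ref{thm:f3} (take $p=3$, $d=2$, $a=k$) and Theorem \ref{thm:fp} (take $a=k$).

\begin{theorem}[Main theorem]\label{thm:main}
Fix $p$, $d$, an integer $a>d$, and constants $k$, $D\ge1$ and $0<\alpha\le1$. Every semantic refutation of an $(a,D,\alpha)$-robust CNF of width at most $k$ on $n$ variables has size $2^{\Omega(n)}$.
\end{theorem}

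\begin{proof}
Let $\cB$ be the family of obstructions and put $D_1=2(2D)^a$. For $0<\theta\le1/(4D)$ we have
\begin{equation}\label{eq:sum}
\sum_{B\in\cB}|B|\,\theta^{|B|}\le n\sum_{j\ge a}(2D\theta)^j\le D_1\theta^an .
\end{equation}
Set
\[
\Delta=\alpha n,\qquad \delta=\frac{\alpha}{2000D_1},\qquad W=\frac{\delta\Delta}{100},\qquad w=\frac{W}{2p},\qquad r=\Bigl\lfloor\frac{w}{100pd}\Bigr\rfloor .
\]
Both $w$ and $r$ are $\Theta(n)$. Since $a>d$, there is a constant $0<\varepsilon\le\delta$ such that, for all large $n$,
\begin{equation}\label{eq:eps}
2\varepsilon n\le w/100\qquad\text{and}\qquad 2D_1\varepsilon^an\le r\varepsilon^d/8 .
\end{equation}
Suppose that a refutation uses the terms $\tau_1,\dots,\tau_S$, where $S\le2^{\gamma n}$. We derive a contradiction when the constant $\gamma>0$ is small enough and $n$ is large.

\paragraph{1. Choosing the multiplier.}
For $T\subseteq[n]$ let $\Psi(T)=\sum_{B\in\cB}|B|\,\delta^{|B\setminus T|}$. Call $T$ \emph{good} if
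\begin{itemize}
\item $T$ contains no obstruction,
\item $|T|\le2\varepsilon n$, and
\item $\Psi(T)\le8D_1\delta^2n$.
\end{itemize}
Each condition is preserved under taking subsets. Let $T\sim\mu_\varepsilon$. By Lemma \ref{lem:harris} and \eqref{eq:sum}, the first condition has probability at least
\[
\prod_{B\in\cB}\bigl(1-\varepsilon^{|B|}\bigr)\ge\exp(-2D_1\varepsilon^an).
\]
Since $a\ge2$, \eqref{eq:sum} also gives $\E\Psi(T)\le\sum_B|B|(2\delta)^{|B|}\le4D_1\delta^2n$. By Markov's inequality, each of the other two conditions has probability at least $1/2$. By Lemma \ref{lem:harris} and \eqref{eq:eps}, $T$ is good with probability at least $\frac14\exp(-r\varepsilon^d/8)$.

For small $\gamma$, this exceeds the failure probability $S\exp(-r\varepsilon^d/2)$ in Theorem \ref{thm:mult}. We may therefore fix a good $T$, together with $g$, $v_i$ and $P_i$ as in that theorem. By \eqref{eq:eps} and the choice of $r$, the functions $g$ and $P_i$ all have degree at most $w$.

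\paragraph{2. Choosing the variables to split on.}
Let $\cU$ consist of the symmetric differences of at most $2p$ of the sets $v_i$, including the empty set. We claim that there is a set $Q\supseteq T$, of size at most $\alpha n$ and containing no obstruction, such that for all $u,u'\in\cU$,
\begin{equation}\label{eq:hit}
|u\oplus u'|\ge\Delta/10\quad\Longrightarrow\quad|(u\oplus u')\cap Q|>2W .
\end{equation}

Draw $Q_1\sim\mu_\delta$. Obtain $Q$ from $T\cup Q_1$ by removing every element outside $T$ that lies in an obstruction contained in $T\cup Q_1$. Since $T$ contains no obstruction, neither does $Q$. We bound the probabilities of three bad events.

The expected number of removed elements is at most $\Psi(T)$. So with probability at least $3/4$, at most $32D_1\delta^2n\le\delta\Delta/40$ elements are removed. Next, with probability at least $3/4$ we have $|Q_1|\le4\delta n$, and then $|Q|\le6\delta n\le\alpha n$. Finally, by the Chernoff bound, a fixed set of size at least $\Delta/10$ meets $Q_1$ in at least $\delta\Delta/20$ elements, except with probability $\exp(-\delta\Delta/80)$. There are at most $(S+1)^{4p}$ sets $u\oplus u'$. For small $\gamma$, with probability more than $1/2$ all those of size at least $\Delta/10$ meet $Q_1$ in that many elements.

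Some $Q_1$ avoids all three bad events. Since $\delta\Delta/20-\delta\Delta/40>2W$, the claim follows. By robustness, $1\notin J_\Delta(F^Q)$.

\paragraph{3. Splitting the refutation.}
Let $\cM=\{u\oplus s:\ u\in\cU,\ |s|\le W\}$. Suppose that two members $u\oplus s$ and $u'\oplus s'$ have the same intersection with $Q$. Then $|(u\oplus u')\cap Q|\le2W$, so $|u\oplus u'|<\Delta/10$ by \eqref{eq:hit}. The two members therefore differ in at most $\Delta/10+2W\le\Delta/3$ places. Let $\cN$ be the space given by Lemma \ref{lem:split}.

For a line $f$, let $\tilde f$ be the result of replacing each term $\tau_i$ by $X^{v_i}P_i$. For a premise $f$ that is a clause polynomial or zero, let $\tilde f=f$; its degree is at most $k\le w$. In all cases $\tilde f=f$ on $\supp(g)$. We show by induction that $g\tilde f\in\cN$.

For a clause polynomial, apply (a), and then apply (b) to each monomial of $g$. Now let $f$ be a line with premises $f'$ and $f''$. Since $f$ vanishes wherever both premises do,
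\[
f=f\,(f')^{p-1}+f\,\bigl(1-(f')^{p-1}\bigr)(f'')^{p-1}.
\]
Put $\varphi=\tilde f\,(\tilde f')^{p-2}$ and $\psi=\tilde f\,\bigl(1-(\tilde f')^{p-1}\bigr)(\tilde f'')^{p-2}$. Then
\[
g\tilde f=\varphi\cdot g\tilde f'+\psi\cdot g\tilde f''.
\]
Indeed, on $\supp(g)$ this is the previous identity multiplied by $g$, and elsewhere both sides are zero.

Multiply any monomial of $\varphi$ or $\psi$ by any monomial of $g\tilde f'$ or $g\tilde f''$. The result is a product of at most $2p-1$ of the monomials $X^{v_i}$ and one monomial of degree at most $2pw=W$. So its index set lies in $\cM$. By (b) and linearity, $g\tilde f\in\cN$.

The last line is $1$, so $g\in\cN$. But $T\subseteq Q$ and $\deg g=|T|$, so $T$ is the only set in $\mon(g)$ whose intersection with $Q$ is $T$. This contradicts (c).
\end{proof}

\section{Proof of the multiplier theorem}\label{sec:mult}

We first approximate the support of each term by a polynomial of low degree, and choose $g$ to vanish on all the errors. This follows Pang \cite{pang}. We work with actual points of the cube rather than modulo the consequences of a formula, which shortens the argument. We then determine the values of a product term on the support of $g$.

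\subsection{Preliminaries}

We measure sets of errors by their Hilbert functions, as in \cite{smo93}. Fix $0<\varepsilon<1/2$ and put $\lambda=\varepsilon/(1-\varepsilon)$, so that $\varepsilon\le\lambda<1$. Fix an order on the monomials in which smaller degrees come first.

\begin{definition}[Hilbert measure]
Let $Z\subseteq\{0,1\}^n$. Let $H_Z(j)$ be the dimension of the space of restrictions to $Z$ of functions of degree at most $j$, with $H_Z(j)=0$ for $j<0$. Call $T\subseteq[n]$ \emph{standard for $Z$} if, as a function on $Z$, the monomial $X^T$ is not a linear combination of earlier monomials. Put
\[
h(Z)=\Pr_{T\sim\mu_\varepsilon}[\,T\text{ is standard for }Z\,].
\]
\end{definition}

Exactly $H_Z(j)$ standard sets have size at most $j$, and $\mu_\varepsilon$ gives $T$ the weight $\lambda^{|T|}(1+\lambda)^{-n}$. Therefore
\begin{equation}\label{eq:series}
h(Z)=\frac{1-\lambda}{(1+\lambda)^n}\sum_{j\ge0}\lambda^jH_Z(j).
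\end{equation}
Since $H_{Z\cup Z'}\le H_Z+H_{Z'}$, it follows that $h(Z\cup Z')\le h(Z)+h(Z')$.

\begin{lemma}[cf.\ \cite{pang}]\label{lem:approx}
Let $Y$ be the set of common zeros of polynomials $q_1,\dots,q_t$ of degree at most $d$, and let $r\ge1$. There is a polynomial $P$ of degree at most $pdr$ that agrees with $\one_Y$ outside a set $Z$ with $h(Z)\le\exp(-r\varepsilon^d/2)$.
\end{lemma}

\begin{proof}
Let $Z$ be any set disjoint from $Y$, and let $q$ be a uniformly random linear combination of $q_1,\dots,q_t$. Let $Z'$ be the part of $Z$ where $q=0$, and let $Z''$ be the rest.

Consider the functions of degree at most $j$ on $Z$, and restrict them to $Z'$. The kernel of this restriction contains $qf$ for every $f$ of degree at most $j-d$. These products span a space of dimension $H_{Z''}(j-d)$. Thus $H_{Z'}(j)\le H_Z(j)-H_{Z''}(j-d)$, and by \eqref{eq:series},
\[
h(Z')\le h(Z)-\lambda^dh(Z'').
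\]

For each $j$, choose $H_Z(j)$ points of $Z$ whose evaluation functionals are linearly independent on the functions of degree at most $j$. Each of these points lies in $Z''$ with probability $1-1/p\ge1/2$. So $\E H_{Z''}(j)\ge H_Z(j)/2$, and hence $\E h(Z'')\ge h(Z)/2$. Some $q$ therefore gives $h(Z')\le(1-\varepsilon^d/2)\,h(Z)$.

Start from the complement of $Y$ and apply this step $r$ times, each time replacing $Z$ by $Z'$. Let $q^{(1)},\dots,q^{(r)}$ be the chosen combinations. The polynomial $P=\prod_i\bigl(1-(q^{(i)})^{p-1}\bigr)$ agrees with $\one_Y$ outside the final set $Z$.
\end{proof}

\subsection{Products of affine forms}

In this subsection $p=3$, and forms are written in the variables $X_i$. On the cube, many independent forms can all be nonzero everywhere, as $X_1,\dots,X_n$ show. We prove that this is essentially the only way for a product to have large support.

\begin{lemma}\label{lem:structure}
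Suppose that the support of $\tau=\prod_j\ell_j$ has density at least $2^{-t}$. Then there is a space $L$ of linear forms with $\dim L\le12t$ such that each factor can be written as
\[
\ell_j=c_jX_{i(j)}+\sigma_j,
\]
where $c_j\in\F_3$ and $\sigma_j$ is a constant plus a form in $L$.
\end{lemma}

\begin{proof}
Consider the matrix of coefficients of the forms, with one row for each factor and one column for each variable. Let $s\ge 0$ be the largest number for which there are $s$ rows and two disjoint sets $I,I'$ of $s$ columns such that both $s\times s$ submatrices are nonsingular. Call these submatrices $M$ and $M'$.

We first bound $s$. Fix the variables outside $I\cup I'$ and choose the others uniformly at random. The values of the $s$ chosen forms make up the vector $MX_I+M'X_{I'}+c$, where $c\in\F_3^s$ is fixed. Let $V$ be an independent uniform vector in $\{+1,-1\}^s$. The probability that all $s$ forms are nonzero is
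\[
2^s\Pr[\,MX_I+M'X_{I'}+c-V=0\,].
\]
For a uniform sign $X$ and a nonzero $b\in\F_3$ we have $\E\,e^{2\pi i bX/3}=-1/2$. Write $\wt$ for Hamming weight. By Fourier inversion on $\F_3^s$, the probability above is at most
\[
\Bigl(\frac23\Bigr)^{s}\sum_{\xi\in\F_3^s}2^{-\wt(\xi M)}\,2^{-\wt(\xi M')}\,2^{-\wt(\xi)}
\ \le\ \Bigl(\frac23\Bigr)^{s}\sum_{\xi\in\F_3^s}8^{-\wt(\xi)}
\ =\ \Bigl(\frac56\Bigr)^{s}.
\]
The inequality is H\"older's, together with the fact that $M$ and $M'$ permute $\F_3^s$. Averaging over the fixed variables gives $2^{-t}\le(5/6)^s$, and so $s\le4t$.

Let $L$ be spanned by the $s$ chosen rows and by the variables in $I\cup I'$. Then $\dim L\le3s\le12t$. Take any row $\ell$. Subtract a combination of the chosen rows to obtain a row $\ell^I$ that vanishes on $I$, and obtain $\ell^{I'}$ in the same way. Suppose that both have at least two nonzero entries outside $I\cup I'$. Then there are distinct columns $i,i'\notin I\cup I'$ with $\ell^I_i\ne0$ and $\ell^{I'}_{i'}\ne0$. Adding the row $\ell$, and adding $i$ to $I$ and $i'$ to $I'$, keeps both submatrices nonsingular. This contradicts the maximality of $s$. So one of $\ell^I,\ell^{I'}$ has at most one nonzero entry outside $I\cup I'$, which gives the required expression.
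\end{proof}

\begin{lemma}\label{lem:product}
Let $\tau$ be a product term with support $Y$, and let $g$ be a function with $\deg(g\one_Y)\le t$. Then $\tau$ agrees on $\supp(g)$ with a function $X^vP$, where $\deg P\le49t$.
\end{lemma}

\begin{proof}
Put $G=g\one_Y$. If $G=0$, then $\tau$ vanishes on $\supp(g)$ and we take $P=0$. Otherwise $Y$ has density at least $2^{-t}$ by Lemma \ref{lem:support}, and we apply Lemma \ref{lem:structure}. Let $X^v$ be the product of the variables $X_{i(j)}$ over all $j$ with $c_j\ne0$.

Partition the cube into cells according to the values of the forms in $L$. The indicator of a cell $\Phi$ is a product of $\dim L$ factors of the form $1-(\ell-b)^2$, so it has degree at most $24t$. On $\Phi$, each $\sigma_j$ equals a constant $\sigma_j(\Phi)$. Hence $\tau=X^v\tau_\Phi$ on $\Phi$, where
\[
\tau_\Phi=\prod_{j:\,c_j\ne0}\bigl(c_j+\sigma_j(\Phi)X_{i(j)}\bigr)\ \prod_{j:\,c_j=0}\sigma_j(\Phi).
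\]
Note that $v$ does not depend on the cell.

Let $I_\Phi=\{i(j):c_j\ne0\text{ and }\sigma_j(\Phi)\ne0\}$. The function $\tau_\Phi$ depends only on the variables in $I_\Phi$, so it has degree at most $|I_\Phi|$. For each $i\in I_\Phi$, some factor of $\tau_\Phi$ vanishes at one of the two values of $X_i$. This is because the nonzero elements of $\F_3$ are exactly $\pm1$. So $\supp(\tau_\Phi)$ has density at most $2^{-|I_\Phi|}$.

The function $G\one_\Phi$ has degree at most $25t$, and its support is contained in $\supp(\tau_\Phi)$. If $|I_\Phi|>25t$, then Lemma \ref{lem:support} forces $G\one_\Phi=0$, which means that $\tau$ vanishes on $\Phi\cap\supp(g)$. Therefore
\[
P=\sum_{\Phi:\ |I_\Phi|\le25t}\one_\Phi\,\tau_\Phi
\]
has the required properties.
\end{proof}

\subsection{Constructing the multiplier}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
We attach a set $Y_i$ to each term. For a term $cX^v\one_Y$ of type $d$, let $Y_i=Y$. For a product term $\prod_j\ell_j$ over $\F_3$, let $Y_i$ be its support, which is the set of common zeros of the quadratic polynomials $\ell_j^2-1$. In both cases Lemma \ref{lem:approx} gives a polynomial $P_i'$ of degree at most $pdr$ that agrees with $\one_{Y_i}$ outside a set $Z_i$ with $h(Z_i)\le\exp(-r\varepsilon^d/2)$.

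Let $Z=\bigcup_iZ_i$. Then $h(Z)\le S\exp(-r\varepsilon^d/2)$, and this is the probability that $T\sim\mu_\varepsilon$ is standard for $Z$. Suppose that $T$ is not standard. Then some function
\[
g=X^T-(\text{a linear combination of earlier monomials})
\]
vanishes on $Z$. It has degree $|T|$, and $T\in\mon(g)$.

On $\supp(g)$ we have $\one_{Y_i}=P_i'$ for every $i$. A term of type $d$ therefore agrees there with $X^v\cdot cP_i'$. For a product term, the function $g\one_{Y_i}=gP_i'$ has degree at most $|T|+pdr$, and Lemma \ref{lem:product} completes the proof.
\end{proof}

\appendix
\section{Proof of the properties of random formulas}

We prove Lemma \ref{lem:random}. The first property is the standard expansion estimate, as in \cite{cs}. Let $m=\lceil\rho n\rceil$ and $c=k-1.1$. For $cs\le n$, the probability that some $s$ clauses lie within a set of $u=\lfloor cs\rfloor$ variables is at most
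\[
\binom ms\binom nu\Bigl(\frac un\Bigr)^{ks}\le\Bigl(\frac{em}{s}\Bigr)^se^{cs}\Bigl(\frac{cs}{n}\Bigr)^{1.1s}\le\Bigl(K\Bigl(\frac sn\Bigr)^{0.1}\Bigr)^s,
\]
where $K$ depends only on $k$ and $\rho$. If $\beta\le1/c$ and $K\beta^{0.1}\le1/2$, the sum of these bounds over $1\le s\le\beta n$ is $o(1)$.

For the second property, let $n_s$ be the number of connected sets of $s$ clauses. A random clause meets a given clause with probability at most $k^2/n$. Summing over spanning trees gives
\[
\E\,n_s\le\binom ms s^{s-2}\Bigl(\frac{k^2}{n}\Bigr)^{s-1}\le K_1^s\,n,\qquad\text{where }K_1=ek^2(\rho+1).
\]
Put $\theta=1/(6K_1)$ and $R=\sum_{s\ge1}\theta^sn_s$. Then $\E R\le n/5$.

For disjoint sets of clause positions, the events of being connected are independent. If two connected sets intersect, their union is connected, and a union of size $s$ arises from at most $3^s$ pairs. Hence
\[
\operatorname{Var}R\le\sum_{s\ge1}(3\theta)^s\,\E\,n_s\le n .
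\]
By Chebyshev's inequality, $R\le n$ with high probability. In that case $n_s\le(6K_1)^sn$ for every $s$. \qed

\end{document}
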